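\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathscr G}
\newcommand{\I}{\mathbb I}
\newcommand{\s}{\mathsf s}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Bayesian uncertainty quantification for the boundary rigidity problem: Bernstein--von Mises theorems without identifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The problem of inferring a Riemannian metric on the disk from noisy travel times between boundary points is studied. Such data determine the metric at best up to an infinite-dimensional group of diffeomorphisms. A Gaussian process prior is placed on the logarithm of the metric tensor, with no choice of gauge and no restriction to simple metrics. For every smooth simple ground truth, the posterior is shown to contract to the correct isometry class, and a Bernstein--von Mises theorem is proved for geometric invariants such as the area, the first Dirichlet eigenvalue and averages of the metric in harmonic coordinates. Credible intervals for these quantities are therefore efficient confidence intervals. The same conclusions are obtained for isotropic media. The proofs rest on a Bernstein--von Mises theorem for regression models that are not identifiable, and on a solution of the Fisher information equation for symmetric $2$-tensors that is smooth up to the boundary.
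\end{abstract}

\section{Introduction}

This article treats the statistical form of the \emph{boundary rigidity problem}, also known as anisotropic travel time tomography. The unknown is a Riemannian metric $g$ on the closed unit disk $M\subset\R^2$. The first arrival time $d_g(x,y)$ between $x,y\in\partial M$ is the infimum of the $g$-lengths of curves in $M$ that join them, and one measures
\begin{equation}\label{model}
Y_i=d_g(X_i)+\varepsilon_i,\qquad i=1,\dots,N.
\end{equation}
The source--receiver pairs $X_i\in\partial M\times\partial M$ are drawn at random and the $\varepsilon_i$ are independent standard Gaussian errors.

If a diffeomorphism $\Phi$ of $M$ fixes the boundary pointwise, then $d_{\Phi^*g}=d_g$. Michel \cite{Mi} conjectured that this is the only ambiguity for \emph{simple} metrics, which are those with strictly convex boundary, no trapped geodesics and no conjugate points. Within a conformal class uniqueness goes back to Mukhometov \cite{Mu}, and Pestov and Uhlmann \cite{PU05} proved the conjecture for surfaces. Stefanov and Uhlmann \cite{SU} obtained local stability estimates.

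Travel time data are often inverted by Bayesian methods, and the spread of the posterior is reported as an error bar \cite{Ta}. The question is whether these error bars are correct. The closest result known to us is that of Tarikere and Zhou \cite{TZ}, who prove consistency when only a conformal factor is unknown and that factor is known near the boundary. To our knowledge the validity of credible sets has been open even in that case, and for general metrics consistency has been open too.

We answer the question for all smooth simple metrics in dimension two. The posterior law of a regular isometry invariant is asymptotically normal at rate $1/\sqrt N$, and its variance is the smallest that the model permits.

Our starting point is the method that Monard, Nickl and Paternain \cite{MNP} developed for non-Abelian $X$-ray transforms and the Schr\"odinger equation, building on \cite{Ca,CR,N20}. If $\I$ is the linearised forward map, they solve the information equation $\I^*\I\tilde\psi=\psi$ and translate the Gaussian prior in the direction $\tilde\psi$. They also found that on the Euclidean disk $\tilde\psi$ is smooth up to the boundary if geodesics are sampled from the area form of the influx boundary, rather than from the symplectic measure. On a surface, sampling the two \emph{endpoints} of a geodesic produces a measure of exactly this kind. Two obstacles remain before the method can be used for \eqref{model}.

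The first is statistical. The theorem in \cite{MNP} needs a posterior that contracts to one known point, near which a single direction $\tilde\psi$ is least favourable. Here the likelihood is constant on an infinite-dimensional orbit. The least favourable direction changes along the orbit, and the prior is not invariant under the group. We split the posterior into a growing number of pieces by a slowly varying partition of unity, and translate each piece in its own direction. All pieces give the same Gaussian limit, so their weights never need to be known.

The second obstacle is analytic. The linearisation is the geodesic $X$-ray transform of $2$-tensors for an arbitrary simple metric, and its kernel is infinite-dimensional. For scalar integrands, smooth solvability is known on disks of constant curvature \cite{Mo20,MMZ}; see \cite{MM} for the general setting. The argument in \cite{MNP} perturbs that explicit theory, which is not available for a general metric. We work in data space instead, and show that the projection onto the closed range of $\I$ is almost diagonal in the Fourier basis of the two endpoints.

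Further Gaussian approximation and coverage results for inverse problems appear in \cite{Bo,N24,Ro,BP,MV}; see also \cite{Nbook}. None of them deals with a gauge group. For partially identified parametric models see \cite{CCT}. Translations that depend on a model index are used for sieve priors in \cite{RR,CR}, and \cite{Rosa} replaces translation by Stein's method.

Section \ref{sec:main} states the results for travel times. The general theorem is formulated in Section \ref{sec:gen}, proved in Section \ref{sec:pf} and applied in Section \ref{sec:ver}. Section \ref{sec:an} contains the geometric analysis. We write $C^k$ and $H^k$ for the usual spaces on $M$, with norms taken in Cartesian components, and `smooth' always means smooth up to the boundary. The symbol $\lesssim$ denotes an inequality up to a constant that does not depend on $N$.

\section{Main results for travel time tomography}\label{sec:main}

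\subsection{Observation setting, prior and posterior}\label{sec:prior}

Let $\lambda$ be a probability measure with a smooth positive density on $\mathcal X=\partial M\times\partial M$. In \eqref{model} the $X_i$ are i.i.d.\ with law $\lambda$ and independent of the errors. We write $D_N=(Y_i,X_i)_{i\le N}$. The noise variance is one only to simplify notation.

Metrics are parameterised by the matrix exponential, $g_\theta=\exp\theta$ with $\theta\in C(M,E)$, and we put $\G(\theta)=d_{g_\theta}$. Two models are treated together.
\begin{itemize}
\item In the \emph{anisotropic model}, $E$ is the space of symmetric $2\times2$ matrices. The gauge group $\mathcal D$ consists of the $C^3$ diffeomorphisms of $M$ that fix $\partial M$ pointwise.
\item In the \emph{isotropic model}, $E$ consists of the multiples of the identity matrix and $\mathcal D=\{\mathrm{id}\}$.
\end{itemize}
The data are generated by a smooth simple metric $g_0=g_{\theta_0}$ of the model, and $P_0$ denotes their law. The metric is not assumed to be known on or near $\partial M$.

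Fix an integer $\alpha\ge6$. Let the components of $\theta'$ in a basis of $E$ be independent Whittle--Mat\'ern processes on $M$ with reproducing kernel Hilbert space (RKHS) $H^\alpha(M)$. Their paths lie in $C^\beta$, where $\beta=\alpha-2$. With the scaling of \cite{MNPa,MNP}, the prior $\Pi$ is the law of
\begin{equation}\label{prior}
\theta=\theta'/\sqrt n,\qquad n=N^{1/(\alpha+1)}.
\end{equation}
Its RKHS norm is $\|\cdot\|_{\mathcal H_N}=\sqrt n\,\|\cdot\|_{H^\alpha}$. We put $\delta_N=n^{-\alpha/2}$, so that $N\delta_N^2=n$. The posterior is
\[
d\Pi(\theta|D_N)\propto e^{\ell_N(\theta)}d\Pi(\theta),\qquad \ell_N(\theta)=-\frac12\sum_{i\le N}\big(Y_i-\G(\theta)(X_i)\big)^2 .
\]
The prior charges metrics that are not simple, and $\G$ is defined for these as well.

\subsection{Normal approximation for geometric invariants}

The first result says that the isometry class is recovered.

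\begin{theorem}\label{thm:rate}
For every $r<1/2$ there is $\alpha(r)$ such that the following holds in both models. If $\alpha\ge\alpha(r)$ and $g_0$ is smooth and simple, then
\[
\Pi\Big(\theta:\ \inf_{\Phi\in\mathcal D}\|\Phi_*g_\theta-g_0\|_{C^2}>N^{-r}\,\Big|\,D_N\Big)\to0\quad\text{in $P_0$-probability.}
\]
\end{theorem}

Inference is possible only for quantities that do not depend on the gauge. Let $\langle\cdot,\cdot\rangle_M$ be the $L^2$ inner product of $2$-tensors defined by $g_0$.

\begin{definition}\label{def:reg}
A real Borel function $\Psi$ on the $C^2$ metrics of the model is a \emph{regular invariant} at $g_0$ if $\Psi(\Phi^*g)=\Psi(g)$ for all $\Phi\in\mathcal D$, and if there is $0\ne\psi\in C^\infty(M,E)$ with
\[
\Psi(g_0+h)=\Psi(g_0)+\langle\psi,h\rangle_M+O(\|h\|_{C^2}^2)\qquad\text{as }h\to0\text{ in }C^2(M,E).
\]
\end{definition}

In the isotropic model this covers the integral of $\theta$, or of the sound speed, against any non-zero smooth function. The following are examples in the anisotropic model.
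\begin{enumerate}
\item The area of $(M,g)$, with $\psi=g_0/2$.
\item The first Dirichlet eigenvalue $\nu$. If $f$ is the normalised eigenfunction for $g_0$, then $\psi=-df\otimes df+\frac12(|df|^2-\nu f^2)g_0$.
\item Averages in harmonic coordinates. Let $U_g=(U^1,U^2):M\to M$ be the $g$-harmonic extension of the identity map of $\partial M$. For smooth $F,F_{ab}$ put
\[
\Psi(g)=\int_M\Big(F(U_g)+\sum_{a,b}F_{ab}(U_g)\langle dU^a,dU^b\rangle_g\Big)dV_g .
\]
The map $g\mapsto U_g$ is smooth on $C^2$ by Schauder theory. Its derivative solves $\Delta\dot U=\operatorname{div}(h^\circ\nabla U)$ with zero boundary values, where $h^\circ$ is the trace-free part of $h$. Integration by parts against the solution of the adjoint Dirichlet problem gives a smooth $\psi$. So $\Psi$ is regular unless its derivative vanishes. These functionals test $\sqrt{\det g}$ and $\sqrt{\det g}\,g^{ab}$ in harmonic coordinates, which together determine the metric.
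\end{enumerate}

The derivative of $g\mapsto d_g$ at a metric $g$ near $g_0$ is
\begin{equation}\label{lin}
\I_gh(x,y)=\frac12\int_0^{d_g(x,y)}h(\dot\gamma(t),\dot\gamma(t))\,dt,
\end{equation}
where $\gamma$ is the unit speed geodesic from $x$ to $y$. Write $\I=\I_{g_0}$. We will show that for each regular invariant there is $\tilde\psi\in C^\infty(M,E)$ solving the information equation
\begin{equation}\label{info}
\langle\I\tilde\psi,\I h\rangle_{L^2(\lambda)}=\langle\psi,h\rangle_M\qquad\text{for all }h\in C(M,E).
\end{equation}
The function $\phi=\I\tilde\psi$ does not depend on the choice of solution. Define
\begin{equation}\label{centre}
\hat\Psi_N=\Psi(g_0)+\frac1N\sum_{i\le N}\varepsilon_i\phi(X_i),\qquad \sigma^2=\|\phi\|^2_{L^2(\lambda)}>0 .
\end{equation}
Convergence in distribution `in $P_0$-probability' means that the bounded Lipschitz distance between the posterior law and the limit law tends to zero in $P_0$-probability.

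\begin{theorem}\label{thm:bvm}
There is a universal $\alpha_0$ such that the following holds in both models. Let $\alpha\ge\alpha_0$, let $g_0$ be smooth and simple, and let $\Psi$ be a regular invariant at $g_0$. Then \eqref{info} has a smooth solution, and for $\theta\sim\Pi(\cdot|D_N)$,
\[
\sqrt N\big(\Psi(g_\theta)-\hat\Psi_N\big)\,\big|\,D_N\ \to^d\ N(0,\sigma^2)\quad\text{in $P_0$-probability.}
\]
\end{theorem}

We do not compute $\alpha_0$. It is governed by the number of derivatives in the stability theorem of \cite{SU}. The analysis in Section \ref{sec:an} is two-dimensional, and we make no claim in higher dimensions.

\subsection{Application to uncertainty quantification}

Let $q_N(p)$ be the posterior $p$-quantile of $\Psi(g_\theta)$ and $z_p$ the standard normal quantile. The limit law in Theorem \ref{thm:bvm} has a continuous, strictly increasing distribution function. Hence
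\[
q_N(p)=\hat\Psi_N+\sigma z_p/\sqrt N+o_{P_0}(1/\sqrt N),\qquad0<p<1 .
\]
By the central limit theorem for \eqref{centre}, the posterior median satisfies $\sqrt N(q_N(1/2)-\Psi(g_0))\to^dN(0,\sigma^2)$, and
\[
P_0\big(q_N(\xi/2)\le\Psi(g_0)\le q_N(1-\xi/2)\big)\to1-\xi,\qquad0<\xi<1.
\]
This interval is obtained from posterior draws alone. One need not align the draws by diffeomorphisms or estimate $\sigma^2$.

The variance is optimal. The submodel $t\mapsto g_0+th$ has Fisher information $\|\I h\|^2_{L^2(\lambda)}$, and \eqref{info} with the Cauchy--Schwarz inequality gives
\[
\sup_{h:\,\I h\ne0}\frac{\langle\psi,h\rangle_M^2}{\|\I h\|^2_{L^2(\lambda)}}=\sigma^2 .
\]
Thus $\sigma^2$ is the semi-parametric information bound \cite[Chapter 25]{vdV}.

\section{BvM in regression models without identifiability}\label{sec:gen}

\subsection{Analytical hypotheses}

In this section and the next, $(\mathcal X,\lambda)$ is any probability space, $E$ is any finite-dimensional vector space, and $(\theta,x)\mapsto\G(\theta)(x)$ is a measurable real function on $C(M,E)\times\mathcal X$. We observe $Y_i=\G(\theta_0)(X_i)+\varepsilon_i$ with $\theta_0\in H^\alpha$, and use the prior \eqref{prior}. The functional $\Psi$ is a measurable function of $\theta$. Put
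\[
r_\theta=\G(\theta)-\G(\theta_0),\qquad\Theta(A,\delta)=\{\theta:\ \|\theta\|_{C^\beta}\le A,\ \|r_\theta\|_{L^2(\lambda)}\le\delta\}.
\]
These sets need not shrink to a point as $\delta\to0$. The first two conditions concern the regularity of $\G$.

\begin{condition}\label{c1}
On each bounded subset of $C(M,E)$, the map $\G$ is bounded and Lipschitz for the supremum norms.
\end{condition}

\begin{condition}\label{c2}
For each $A$ there are $\delta,\epsilon,C>0$ with the following property. On the $C^2$-ball of radius $\epsilon$ about any point of $\Theta(A,\delta)$ there are linear maps $D\G_\theta$ such that, for $\theta,\theta'$ in that ball,
\begin{gather*}
\|D\G_\theta h\|_\infty\le C\|h\|_\infty,\qquad
\|(D\G_\theta-D\G_{\theta'})h\|_\infty\le C\|\theta-\theta'\|_{C^2}\|h\|_{C^2},\\
\|\G(\theta')-\G(\theta)-D\G_\theta(\theta'-\theta)\|_\infty\le C\|\theta-\theta'\|^2_{C^2}.
\end{gather*}
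\end{condition}

The third condition replaces a single least favourable direction by a family of directions with nearly the same image $\phi$. The family need not be continuous, or even measurable, in the base point.

\begin{condition}\label{c3}
There is a bounded measurable $\phi:\mathcal X\to\R$ with the following property. For each $A$ there is $C$ such that, for all small $\delta$ and all $\theta\in\Theta(A,\delta)$,
\begin{equation}\label{c3a}
|\Psi(\theta)-\Psi(\theta_0)-\langle r_\theta,\phi\rangle_{L^2(\lambda)}|\le C\delta^{3/2},
\end{equation}
and there is $v_\theta\in C^2(M,E)$ with
\begin{equation}\label{c3b}
\|v_\theta\|_{C^2}\le C,\qquad\|D\G_\theta v_\theta-\phi\|_\infty\le C\delta^{3/4}.
\end{equation}
\end{condition}

\subsection{Bernstein--von Mises theorem}

\begin{theorem}\label{thm:gen}
Let $\alpha\ge6$ and assume Conditions \ref{c1}--\ref{c3}. Put $W_N=N^{-1/2}\sum_{i\le N}\varepsilon_i\phi(X_i)$. Then for $\theta\sim\Pi(\cdot|D_N)$,
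\[
\sqrt N\big(\Psi(\theta)-\Psi(\theta_0)\big)-W_N\,\big|\,D_N\ \to^d\ N\big(0,\|\phi\|^2_{L^2(\lambda)}\big)\quad\text{in $P_0$-probability.}
\]
\end{theorem}

\section{Proof of Theorem \ref{thm:gen}}\label{sec:pf}

As in \cite{CR,MNP}, we prove convergence of a localised Laplace transform. The new step is to attach a random label $j$ to each posterior draw, and to let the translation depend on the label.

\subsection{Localisation of the posterior measure}

The first lemma follows the standard argument for rescaled priors in \cite{MNPa,Nbook}.

\begin{lemma}\label{lem:loc}
There are constants $A,A'$ such that $\Pi(\Theta(A,A\delta_N)|D_N)\to1$ in $P_0$-probability. Moreover, $\Pi(T_N|D_N)\to0$ in $P_0$-probability for any measurable sets with $\Pi(T_N)\le e^{-A'n}$.
\end{lemma}

\begin{proof}
The base process satisfies $-\log\Pr(\|\theta'\|_\infty\le\epsilon)\lesssim\epsilon^{-2/(\alpha-1)}$ as $\epsilon\to0$, see \cite{vZ}. Since $\sqrt n\delta_N=n^{-(\alpha-1)/2}$, the Cameron--Martin theorem gives
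\[
\Pi(\|\theta-\theta_0\|_\infty\le\delta_N)\ge e^{-n\|\theta_0\|^2_{H^\alpha}/2}\Pr(\|\theta'\|_\infty\le\sqrt n\delta_N)\ge e^{-Cn}.
\]
On this set the Kullback--Leibler divergence and variation of one observation are $O(\delta_N^2)$, by Condition \ref{c1}. This gives the second claim \cite[Theorem 8.20]{GV}.

Next consider the set of all $\theta=\theta^{(1)}+\theta^{(2)}$ with
\[
\|\theta^{(1)}\|_{H^\alpha}\le A_1,\qquad\|\theta^{(2)}\|_\infty\le\delta_N,\qquad\|\theta\|_{C^\beta}\le A_1 .
\]
By Borell's inequality its complement has prior mass at most $e^{-cA_1^2n}$ for large $A_1$. Its metric entropy for $\|\cdot\|_\infty$ at radius $3\delta_N$ is $O(\delta_N^{-2/\alpha})=O(n)$. On this set the regression functions are uniformly bounded, so the Hellinger distance is equivalent to their $L^2(\lambda)$ distance. The first claim now follows from the contraction theorem \cite[Theorem 8.9]{GV}.
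\end{proof}

Put $\Theta_N^-=\Theta(A,A\delta_N)$ and $\Theta_N=\Theta(2A,2A\delta_N)$. Since $\beta\ge4$, a ball of $C^\beta$ has $C^2$-entropy $O(1/\epsilon)$ at radius $\epsilon$. We can therefore choose a $1/n$-net $\theta_1,\dots,\theta_L\in\Theta_N$ of $\Theta_N$ for the $C^2$ norm with $\log L\lesssim n$.

Extend the fields $v_{\theta_j}$ of \eqref{c3b} to $\R^2$ with bounded $C^2$ norms, and convolve them with an even mollifier at scale $n^{-1/3}$. This changes them by $O(n^{-2/3})$ in supremum norm. The resulting fields $v_j$ satisfy, uniformly in $j$,
\begin{equation}\label{vj}
\|v_j\|_{C^2}\lesssim1,\qquad\|v_j\|_{C^\alpha}\lesssim n^{(\alpha-2)/3}=N^{1/3}/n,\qquad\|D\G_{\theta_j}v_j-\phi\|_\infty\lesssim n^{-2/3}.
\end{equation}
In particular $\|v_j\|^2_{\mathcal H_N}\lesssim N^{2/3}/n$. None of these choices depends on the data.

Define a partition of unity on $C^2(M,E)$, and a probability measure on pairs $(\theta,j)$, by
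\[
\chi_j(\theta)=\frac{\exp(-n^3\|\theta-\theta_j\|_{C^2})}{\sum_{k\le L}\exp(-n^3\|\theta-\theta_k\|_{C^2})},\qquad\tilde\Pi(d\theta,j)=\chi_j(\theta)\,\Pi(d\theta|D_N).
\]
The first marginal of $\tilde\Pi$ is the posterior. By the triangle inequality,
\begin{equation}\label{chi}
|\log\chi_j(\theta+h)-\log\chi_j(\theta)|\le2n^3\|h\|_{C^2}.
\end{equation}
Let $\langle\theta,v_j\rangle_{\mathcal H_N}$ denote the usual measurable linear extension of the RKHS inner product, and put
\begin{align*}
G_N&=\{(\theta,j):\ \theta\in\Theta_N,\ \|\theta-\theta_j\|_{C^2}\le3/n,\ |\langle\theta,v_j\rangle_{\mathcal H_N}|\le2N^{5/12}\},\\
G_N^-&=\{(\theta,j):\ \theta\in\Theta_N^-,\ \|\theta-\theta_j\|_{C^2}\le2/n,\ |\langle\theta,v_j\rangle_{\mathcal H_N}|\le N^{5/12}\}.
\end{align*}
For $t\in\R$ define
\[
\theta_{t,j}=\theta-tv_j/\sqrt N,\qquad\mathcal T_t(\theta,j)=(\theta_{t,j},j).
\]

\begin{lemma}\label{lem:good}
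For each fixed $t\in\R$, $\tilde\Pi(\mathcal T_tG_N)\to1$ in $P_0$-probability.
\end{lemma}

\begin{proof}
Each $\theta\in\Theta_N^-$ is within $1/n$ of the net. So the labels with $\|\theta-\theta_j\|_{C^2}>2/n$ have total weight at most $Le^{-n^2}\to0$. Under the prior, $\langle\theta,v_j\rangle_{\mathcal H_N}$ is centred Gaussian with variance $O(N^{2/3}/n)$. Hence
\[
\Pi\Big(\max_j|\langle\theta,v_j\rangle_{\mathcal H_N}|>N^{5/12}\Big)\le2L\exp(-cnN^{1/6}).
\]
Lemma \ref{lem:loc} now gives $\tilde\Pi(G_N^-)\to1$.

Adding $tv_j/\sqrt N$ to $\theta$ changes its $C^\beta$ norm by $o(1)$. It changes $\theta$ in $C^2$, and $r_\theta$ in supremum norm, by $O(N^{-1/2})$, which is both $o(1/n)$ and $o(\delta_N)$. It changes $\langle\theta,v_j\rangle_{\mathcal H_N}$ by $O(N^{1/6})$. Thus $G_N^-\subset\mathcal T_tG_N$ for large $N$.
\end{proof}

\subsection{Uniform expansion of the likelihood}

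Put $Z(\theta)=\sqrt N\langle r_\theta,\phi\rangle_{L^2(\lambda)}-W_N$ and $\sigma^2=\|\phi\|^2_{L^2(\lambda)}$.

\begin{proposition}\label{prop:lan}
For each fixed $t\in\R$,
\[
\sup_{(\theta,j)\in G_N}\big|tZ(\theta)+\ell_N(\theta)-\ell_N(\theta_{t,j})-t^2\sigma^2/2\big|=o_{P_0}(1).
\]
\end{proposition}

\begin{proof}
By Condition \ref{c2},
\[
r_\theta-r_{\theta_{t,j}}=\frac t{\sqrt N}(\phi+e_{\theta,j}),\qquad e_{\theta,j}=\int_0^1D\G_{\theta_{st,j}}v_j\,ds-\phi .
\]
The same condition and \eqref{vj} give $\|e_{\theta,j}\|_\infty\lesssim n^{-2/3}$ on $G_N$. They also show that for fixed $j$ the map $\theta\mapsto e_{\theta,j}$ is Lipschitz from $C^2$ to the supremum norm, uniformly in $j$ and $N$.

Let $\mathbb P_N$ be the empirical measure of the $X_i$ and $\mathbb G_N=\sqrt N(\mathbb P_N-\lambda)$. Expanding the squares in $\ell_N$, the expression inside the absolute value equals
\begin{equation}\label{rem}
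\frac t{\sqrt N}\sum_i\varepsilon_ie_{\theta,j}(X_i)-t\,\mathbb G_N\big(r_\theta(\phi+e_{\theta,j})\big)-t\sqrt N\langle r_\theta,e_{\theta,j}\rangle_{L^2(\lambda)}+\frac{t^2}2\big(\mathbb P_N(\phi+e_{\theta,j})^2-\sigma^2\big).
\end{equation}
The last term is uniformly $o_{P_0}(1)$, by the law of large numbers for $\phi^2$. The third is $O(\sqrt N\delta_Nn^{-2/3})=O(n^{-1/6})$.

The classes $\{e_{\theta,j}\}$ and $\{r_\theta(\phi+e_{\theta,j})\}$, indexed by $G_N$, are uniformly bounded. Each is a union of $L$ Lipschitz images of subsets of a $C^\beta$-ball. Their supremum norm entropy at radius $\epsilon$ is therefore $O(n+1/\epsilon)$. With $\rho=Cn^{-2/3}$, the entropy integral up to $\rho$ is at most a multiple of
\[
\mathscr J=\int_0^\rho\sqrt{n+1/\epsilon}\,d\epsilon\lesssim n^{-1/6}.
\]
Dudley's inequality, applied conditionally on the $X_i$, bounds the expected supremum of the first term of \eqref{rem} by $O(\mathscr J)$. The functions in the second term have $L^2(\lambda)$ norm $O(\delta_N)\le\rho$. The maximal inequality \cite[Lemma 3.4.2]{VW} bounds its expected supremum by a multiple of
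\[
\mathscr J\Big(1+\frac{\mathscr J}{\rho^2\sqrt N}\Big)\lesssim n^{-1/6}.\qedhere
\]
\end{proof}

\subsection{Gaussian change of variables}

Let $G_{N,j}=\{\theta:(\theta,j)\in G_N\}$. Since $n^3/\sqrt N=n^{(5-\alpha)/2}\to0$, the bound \eqref{chi} gives $\chi_j(\theta)=e^{o(1)}\chi_j(\theta_{t,j})$ uniformly. With Proposition \ref{prop:lan} we obtain
\[
\int_{G_N}e^{tZ}d\tilde\Pi=e^{t^2\sigma^2/2+o_{P_0}(1)}\,\frac{\sum_j\int_{G_{N,j}}\chi_j(\theta_{t,j})e^{\ell_N(\theta_{t,j})}d\Pi(\theta)}{\int e^{\ell_N}d\Pi}.
\]
In the $j$th integral substitute $\vartheta=\theta_{t,j}$. By the Cameron--Martin theorem this introduces the density
\[
\exp\Big(-\frac t{\sqrt N}\langle\vartheta,v_j\rangle_{\mathcal H_N}-\frac{t^2}{2N}\|v_j\|^2_{\mathcal H_N}\Big),
\]
which is $\exp(O(N^{-1/12}))$ uniformly on $\mathcal T_tG_N$. Summing over $j$ and using Lemma \ref{lem:good},
\[
\int_{G_N}e^{tZ}d\tilde\Pi=e^{t^2\sigma^2/2+o_{P_0}(1)}\,\tilde\Pi(\mathcal T_tG_N)\to e^{t^2\sigma^2/2}\quad\text{in $P_0$-probability.}
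\]
The set $G_N$ does not depend on $t$, and $\tilde\Pi(G_N)\to1$. Every subsequence has a further subsequence along which these limits hold almost surely for all rational $t$. Hence $Z|D_N\to^dN(0,\sigma^2)$ in $P_0$-probability.

Finally, by \eqref{c3a}, the variable in Theorem \ref{thm:gen} differs from $Z$ on $\Theta_N$ by $O(\sqrt N\delta_N^{3/2})=O(n^{(2-\alpha)/4})=o(1)$. This proves the theorem. \qed

\section{Proofs for travel time tomography}\label{sec:ver}

We prove Theorems \ref{thm:rate} and \ref{thm:bvm} by checking the hypotheses of Section \ref{sec:gen}, using the three results stated in Section \ref{sec:anmain}.

\smallskip\noindent\textbf{Condition \ref{c1}.} On a bounded subset of $C(M,E)$ we have $g_\theta\le(1+C\|\theta-\theta'\|_\infty)^2g_{\theta'}$ as quadratic forms. Lengths of curves, and hence distances, obey the corresponding inequality. This gives the condition. Theorem \ref{thm:rate} now follows from Lemma \ref{lem:loc} and Proposition \ref{prop:stab}, with $\mu$ and $\alpha$ chosen so that $\mu\alpha/(2\alpha+2)>r$.

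\smallskip\noindent\textbf{Condition \ref{c2}.} Choose $\alpha_0\ge6$ so that Proposition \ref{prop:stab} holds with $\mu=3/4$ for all $\beta\ge\alpha_0-2$. Given $\theta\in\Theta(A,\delta)$, let $\Phi$ be the diffeomorphism it provides. The maps $\Phi_*$ and $\Phi^*$ are uniformly bounded on tensors of class $C^0$, $C^1$ and $C^2$, and
\begin{equation}\label{equiv}
d_{\Phi_*g}=d_g,\qquad\I_{\Phi_*g}(\Phi_*h)=\I_gh .
\end{equation}
For small $\delta$, Lemma \ref{lem:fwd} therefore holds on a $C^2$-ball of fixed radius about $g_\theta$, with uniform constants. Composing with the smooth map $\exp$ gives the condition.

\smallskip\noindent\textbf{Condition \ref{c3}.} In the anisotropic model, invariance of $\Psi$ under the flow of a compactly supported vector field $\zeta$ gives $\langle\psi,\mathcal L_\zeta g_0\rangle_M=0$. So $\psi$ is divergence free. In both models Theorem \ref{thm:info} then provides a smooth solution $\tilde\psi$ of \eqref{info}, and we put $\phi=\I\tilde\psi$.

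Let $\theta$ and $\Phi$ be as above and put $k=\Phi_*g_\theta-g_0$, so that $\|k\|_{C^2}\lesssim\delta^{3/4}$. By Definition \ref{def:reg}, \eqref{info} and Lemma \ref{lem:fwd},
\[
\Psi(g_\theta)-\Psi(g_0)=\langle\I k,\phi\rangle_{L^2(\lambda)}+O(\delta^{3/2})=\langle d_{g_\theta}-d_{g_0},\phi\rangle_{L^2(\lambda)}+O(\delta^{3/2}).
\]
This is \eqref{c3a}. The exponential is a diffeomorphism from $E$ onto the positive definite matrices in $E$, so we may define pointwise
\[
v_\theta=(D\exp_\theta)^{-1}\Phi^*\tilde\psi .
\]
These fields are bounded in $C^2$. By \eqref{equiv} and Lemma \ref{lem:fwd},
\[
D\G_\theta v_\theta=\I_{g_0+k}\tilde\psi=\phi+O(\delta^{3/4}),
\]
which is \eqref{c3b}. Theorem \ref{thm:bvm} follows from Theorem \ref{thm:gen}. \qed

\section{Analytical results for the boundary distance function}\label{sec:an}

\subsection{Main results}\label{sec:anmain}

Throughout, $g_0$ is a smooth simple metric on $M$.

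\begin{lemma}\label{lem:fwd}
For $g,g'$ in a small $C^2$-neighbourhood of $g_0$, shortest curves between boundary points are unique geodesics, and
\begin{gather*}
\|\I_gh\|_\infty\lesssim\|h\|_\infty,\qquad\|(\I_g-\I_{g'})h\|_\infty\lesssim\|g-g'\|_{C^1}\|h\|_{C^1},\\
\|d_{g'}-d_g-\I_g(g'-g)\|_\infty\lesssim\|g-g'\|^2_{C^1}.
\end{gather*}
\end{lemma}

The next estimate does not assume that $g_\theta$ is simple or close to $g_0$.

\begin{proposition}\label{prop:stab}
For each $\mu\in(0,1)$ there is $\beta(\mu)$ such that the following holds in both models. For all integers $\beta\ge\beta(\mu)$ and all $A$ there is $C$ such that, for all small $\delta$, every $\theta\in\Theta(A,\delta)$ admits $\Phi\in\mathcal D$ with
\[
\|\Phi\|_{C^3}+\|\Phi^{-1}\|_{C^3}\le C,\qquad\|\Phi_*g_\theta-g_0\|_{C^2}\le C\delta^\mu .
\]
\end{proposition}

The main analytical result is the inversion of the information operator.

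\begin{theorem}\label{thm:info}
Let $\psi\in C^\infty(M,E)$. In the anisotropic model assume that $\psi$ is divergence free for $g_0$. Then \eqref{info} has a solution $\tilde\psi\in C^\infty(M,E)$.
\end{theorem}

\subsection{Geometric preliminaries}

We follow \cite{PSU}. Let $SM$ be the unit circle bundle of $g_0$, $\varphi_t$ the geodesic flow, $X$ its generator and $V$ the generator of the fibre rotations. A \emph{first integral} is a function with $Xw=0$. Let $\tau$ be the exit time and $\tilde\tau(x,v)=\tau(x,v)-\tau(x,-v)$. On $\partial SM$, the function $\tilde\tau$ is a smooth positive multiple of $\langle v,\nu\rangle$, where $\nu$ is the inward normal \cite[Section 6.3]{MNP}. The scattering relation $\s(x,v)=\varphi_{\tilde\tau(x,v)}(x,v)$ is a smooth involution of $\partial SM$.

A function on $SM$ has a fibrewise Fourier expansion $u=\sum u_k$ with $Vu_k=iku_k$. The smooth functions of degree $k$ form the space $\Omega_k$. We have $X=\eta_++\eta_-$ with $\eta_\pm:\Omega_k\to\Omega_{k\pm1}$. By uniformisation there is a smooth coordinate $z$ that maps $M$ onto the closed unit disk, with $g_0=e^{2\kappa}|dz|^2$. If $\omega$ is the angle of $v$ in this coordinate, then
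\begin{equation}\label{eta}
\begin{split}
\eta_+(ae^{ik\omega})&=e^{(k-1)\kappa}\,\partial(ae^{-k\kappa})\,e^{i(k+1)\omega},\\
\eta_-(ae^{ik\omega})&=e^{-(k+1)\kappa}\,\bar\partial(ae^{k\kappa})\,e^{i(k-1)\omega}.
\end{split}
\end{equation}
We identify a tensor $h$ with the function $h(v,v)$. After complexification, the smooth conformal tensors form $\mathcal S_0=\Omega_0$, and all smooth symmetric $2$-tensors form $\mathcal S_2=\Omega_{-2}\oplus\Omega_0\oplus\Omega_2$.

We use the following published results. The last two require solenoidal injectivity of the $X$-ray transform on $2$-tensors, which holds on every simple surface \cite{Sh,PSU13}.
\begin{enumerate}
\item[(F1)] A smooth $\s$-invariant function on $\partial SM$ is the boundary value of a smooth first integral \cite{PU05}.
\item[(F2)] Every $f\in C^\infty(M)$ equals $w_0$ for some smooth first integral $w$ \cite{PU05}.
\item[(F3)] For $f\in C_c^\infty(M^{\rm int})$ let $u=\int_0^\tau f\circ\varphi_t\,dt$ and $Wf=\eta_-u_1-\eta_+u_{-1}$. Then $W$ has an integral kernel in $C^\infty(M\times M)$. This is the smoothing operator of \cite[Section 5]{PU04}, up to a constant factor. Smoothness at $\partial M$ follows by applying that result on a slightly larger simple disk.
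\item[(F4)] For every smooth divergence free symmetric $2$-tensor $\psi$ there is a smooth first integral $w$ with $\langle\psi,h\rangle_M=\int_{SM}hw$ for all $h$ \cite[Theorem 1.2]{PZ}.
\item[(F5)] For each $\mu<1$ there is $k$, independent of $g_0$, with the following property. Every $g$ in some $C^k$-neighbourhood of $g_0$ satisfies $\|g-\Phi^*g_0\|_{C^2}\le C\|d_g-d_{g_0}\|_\infty^\mu$ for a diffeomorphism $\Phi$ fixing $\partial M$ pointwise, with $C$ independent of $g$ \cite[Theorem 1.8]{SU}.
\end{enumerate}

\subsection{Linearising $d_g$. Proof of Lemma \ref{lem:fwd}}

The boundary remains strictly convex for $g$ near $g_0$, so shortest curves are geodesics. Parameterise them on $[0,1]$ and write the geodesic equation as $\ddot\gamma=F_g(\gamma,\dot\gamma)$. Let $\gamma,\gamma'$ be shortest curves from $x$ to $y$ for $g,g'$. The $g_0$-geodesic $\gamma^0$ from $x$ to $y$ is unique. By compactness, $\gamma$ and $\gamma'$ are therefore as close to $\gamma^0$ in $C^1$ as we wish, uniformly in $(x,y)$, once the neighbourhood is small.

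By the mean value theorem, $\zeta=\gamma'-\gamma$ solves
\[
\ddot\zeta+A_1\dot\zeta+A_2\zeta=(F_{g'}-F_g)(\gamma',\dot\gamma'),\qquad\zeta(0)=\zeta(1)=0 .
\]
Here $A_1,A_2$ are uniformly close to the coefficients of the Jacobi equation along $\gamma^0$. As $g_0$ has no conjugate points, the Dirichlet problem for that equation is invertible, and uniformly so on the compact set of pairs $(x,y)$. Hence $\|\zeta\|_{C^1}\lesssim\|g-g'\|_{C^1}$. Taking $g=g'$ gives uniqueness.

We have $\I_gh=\frac12\int_0^1h(\dot\gamma,\dot\gamma)/|\dot\gamma|_g\,dt$. The integrand is homogeneous of degree one in $\dot\gamma$, and so Lipschitz in it. The first two estimates follow. If $\mathrm L_g$ denotes length, then
\[
\mathrm L_{g'}(\gamma')-\mathrm L_g(\gamma')\le d_{g'}(x,y)-d_g(x,y)\le\mathrm L_{g'}(\gamma)-\mathrm L_g(\gamma).
\]
Up to $O(\|g-g'\|_\infty^2)$, the outer terms are $\I_{g'}(g'-g)$ and $\I_g(g'-g)$. So the third estimate follows from the second. \qed

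\subsection{Global stability. Proof of Proposition \ref{prop:stab}}

Posterior draws have only finitely many derivatives and need not be simple. We therefore need the following form of the Pestov--Uhlmann theorem. Its proof adapts the arguments of \cite{LSU,PU05,Cr}, see also \cite{PSU}. We give it to show that (F2) is needed only for the smooth metric.

\begin{lemma}\label{lem:rigid}
Let $g$ be a $C^k$ metric on $M$, $k\ge10$, with $d_g=d_{g_0}$ on $\mathcal X$. Then $g=\Phi^*g_0$ for a $C^{k+1}$ diffeomorphism $\Phi$ that fixes $\partial M$ pointwise.
\end{lemma}

\begin{proof}
\emph{Step 1: boundary jets.} Letting $y\to x$ shows that the two metrics induce the same arc length on $\partial M$. After pulling $g$ back by a $C^{k-1}$ diffeomorphism fixing $\partial M$, they have the same boundary normal coordinates:
\[
g=dr^2+G^2ds^2,\qquad g_0=dr^2+G_0^2ds^2,\qquad G\in C^{k-2}.
\]
Suppose there is a smallest $l\le k-2$ such that $\partial_r^l(G-G_0)$ is non-zero at some boundary point. Near that point $G-G_0$ has a strict sign for $r>0$. Take two nearby boundary points. If $G<G_0$, the $g_0$-geodesic between them is strictly shorter for $g$, a contradiction. If $G>G_0$, a $g$-shortest curve between them has $g_0$-length at most $d_g=d_{g_0}$. It is then the $g_0$-geodesic, whose $g$-length exceeds $d_{g_0}$, again a contradiction.

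So the jets agree to order $k-2$, and $\partial M$ is strictly convex for $g$. Extend $g_0$ smoothly beyond $M$, and extend $g$ by $g_0$ as a $C^{k-2}$ metric.

\emph{Step 2: conjugacy.} A $g$-shortest curve between distinct boundary points is a geodesic. Since $d_g$ is smooth off the diagonal, the first variation formula shows that it has the same initial and final velocities as the $g_0$-geodesic. Every inward vector arises in this way. Thus every $g$-geodesic entering $M$ is minimising, and has the same exit vector and exit time as for $g_0$.

These orbits, together with the vectors tangent to $\partial M$, form a compact subset of the unit bundle $S_gM$. This subset is also open, by strict convexity, so it is all of $S_gM$. A minimising geodesic can have conjugate points only at its two ends. This is excluded too, because the exit point has non-zero derivative in the entry angle, as it does for $g_0$. Hence $g$ is simple.

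Define $\Xi=\varphi_{-t}\circ\varphi^g_t:S_gM\to SM$, where $t$ is locally constant and slightly larger than the exit time. This $C^{k-3}$ map conjugates the flows, commutes with $v\mapsto-v$, and is the identity over $\partial M$.

\emph{Step 3: the conformal class.} By (F2) there is a smooth first integral $w$ on $SM$ with $w_0=z$, and we may take it even in $v$. Put $w^+=\sum_{j\ge0}w_j$. By \eqref{eta}, $Xw^+=\eta_-z=0$. Then $\tilde w=w^+\circ\Xi$ is an even first integral for $g$, and it has no negative Fourier modes over $\partial M$.

On $S_gM$, with the operators of $g$, put $u=\sum_{j<0}\tilde w_j\in C^{k-4}$. This function vanishes on the boundary, and $Xu=-\eta_-\tilde w_0$ has degree $-1$. In particular $\|VXu\|=\|Xu\|$. With $K$ the curvature of $g$, the Pestov identity reads
\[
\|VXu\|^2=\|XVu\|^2-\langle KVu,Vu\rangle+\|Xu\|^2 .
\]
It is an integration by parts and is valid at this regularity. It gives $\|XVu\|^2-\langle KVu,Vu\rangle=0$. By Santal\'o's formula this is an integral of index forms, which are positive definite. So $Vu=0$, hence $u=0$ and $\eta_-\tilde w_0=0$.

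Thus $\tilde w_0$ is holomorphic for $g$ and equals $z$ on $\partial M$. By the argument principle it is a bijection onto the closed disk. Its differential is invertible in the interior by injectivity, and on $\partial M$ because its tangential derivative is non-zero. Therefore $\Phi=z^{-1}\circ\tilde w_0$ is a diffeomorphism fixing $\partial M$, with $\Phi_*g=c^2g_0$ for a positive function $c$.

\emph{Step 4: the conformal factor.} The exit times agree, so the areas agree by Santal\'o's formula: $\int c^2dV_{g_0}=\int dV_{g_0}$. Along each maximal $g_0$-geodesic the integral of $c$ is at least $d_g=d_{g_0}$. The same formula then gives $\int c\,dV_{g_0}\ge\int dV_{g_0}$. Hence $\int(c-1)^2dV_{g_0}\le0$ and $c=1$.

Undoing the change of coordinates in Step 1, the original metric is $g=\Phi^*g_0$ with $\Phi\in C^{k-3}$. The Christoffel symbols satisfy
\begin{equation}\label{chr}
\partial_i\partial_j\Phi^a=\Gamma(\Phi^*g_0)^l_{ij}\,\partial_l\Phi^a-\big(\Gamma(g_0)^a_{bc}\circ\Phi\big)\,\partial_i\Phi^b\,\partial_j\Phi^c ,
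\end{equation}
and iterating this identity gives $\Phi\in C^{k+1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
Consider the anisotropic model. If the claim fails, there are $\delta_i\to0$ and $\theta_i\in\Theta(A,\delta_i)$ for which it fails with $C=i$. Along a subsequence, $g_{\theta_i}$ converges in $C^{\beta-1}$ to a metric with the same boundary distances as $g_0$. By Lemma \ref{lem:rigid} there is one $C^\beta$ diffeomorphism, fixing $\partial M$, whose push-forwards $g_i$ of $g_{\theta_i}$ converge to $g_0$ in $C^{\beta-1}$.

For large $i$ the $g_i$ are simple. By the inverse function theorem, the functions $d_{g_i}^2(x,y)=|\exp_x^{-1}y|^2_{g_i}$ are bounded in $C^{\beta-2}(\mathcal X)$. The difference $d_{g_i}^2-d_{g_0}^2$ vanishes on the diagonal, and $d_{g_0}(x,y)\gtrsim|x-y|$. The embedding $H^3(\mathcal X)\subset C^1(\mathcal X)$ and interpolation then give
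\[
\|d_{g_i}-d_{g_0}\|_\infty\lesssim\|d^2_{g_i}-d^2_{g_0}\|_{C^1}\lesssim\delta_i^{1-3/(\beta-2)} .
\]
Apply (F5) with exponent $\sqrt\mu$. If $\beta$ is large in terms of $\mu$, we obtain boundary-fixing diffeomorphisms $\Phi_i$ with $\|g_{\theta_i}-\Phi_i^*g_0\|_{C^2}\lesssim\delta_i^\mu$. The metrics $\Phi_i^*g_0$ are then bounded in $C^2$ and uniformly positive. So $D\Phi_i$ and its inverse are bounded, and \eqref{chr} bounds $\Phi_i^{\pm1}$ in $C^3$. Pushing forward by $\Phi_i$ contradicts the choice of $\theta_i$.

In the isotropic model, apply the result just proved with exponent $\sqrt\mu$, and put $\epsilon=\delta^{\sqrt\mu}$. Use the standard complex coordinate on $M$, in which both metrics are conformal. The $dz^2$-component of $\Phi^*g_0$ is a positive multiple of $\partial\Phi\,\overline{\bar\partial\Phi}$, and it is $O(\epsilon)$. Also $|\partial\Phi|^2\ge\det D\Phi\gtrsim1$. Hence $\|\bar\partial\Phi\|_\infty\lesssim\epsilon$. Since $\Phi-\mathrm{id}$ vanishes on $\partial M$,
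\[
\|\partial(\Phi-\mathrm{id})\|_{L^2}=\|\bar\partial\Phi\|_{L^2}\lesssim\epsilon .
\]
It follows that $\|\Phi-\mathrm{id}\|_{H^1}\lesssim\epsilon$ and $\|g_\theta-g_0\|_{L^2}\lesssim\epsilon$. Interpolation gives $\|g_\theta-g_0\|_{C^2}\lesssim\epsilon^{1-4/\beta}\le\delta^\mu$ for large $\beta$.
\end{proof}

\subsection{Solving the information equation. Proof of Theorem \ref{thm:info}}

\subsubsection{Endpoint coordinates}

We work in the coordinate $z$ and label boundary points by their angle $x$. For $(x,v)\in\partial SM$ let $y$ be the angle of the base point of $\s(x,v)$. Normalise it continuously by $y=x$ when $v$ is the positive tangent vector.

Then $\partial y/\partial\omega>0$. For non-tangent $v$ the derivative is non-zero because there are no conjugate points. For tangent $v$ it is positive because $\tilde\tau/\langle v,\nu\rangle$ is smooth and positive. Geodesics between boundary points are unique, so $y$ increases by $2\pi$ when $v$ turns by $\pi$. Thus $(x,y)$ are global smooth coordinates on $\partial SM$, modulo the lattice generated by $(2\pi,2\pi)$ and $(0,4\pi)$. Inward vectors correspond to $0<y-x<2\pi$, and
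\[
\s(x,y)=(y,x),\qquad v\mapsto-v\ \text{ becomes }\ (x,y)\mapsto(x,y+2\pi).
\]

Let $\mathcal O$ be the space of $L^2$ functions on $\partial SM$ that are odd in $v$, with the normalised measure $dx\,dy$. It has the orthonormal basis
\[
e_{jk}=e^{i(jx+ky)},\qquad j,k\in\mathbb Z+\tfrac12 .
\]
Let $\mathcal H=\{F\in\mathcal O:\s^*F=-F\}$, with basis $(e_{jk}-e_{kj})/\sqrt2$, $j>k$. Let $\mathcal E$ be the set of smooth elements of $\mathcal H$. For smooth $f$ on $SM$ define the signed transform
\[
Jf=\int_0^{\tilde\tau}f\circ\varphi_t\,dt\quad\text{on }\partial SM .
\]
It maps even functions into $\mathcal E$, and
\begin{equation}\label{ftc}
J(Xu)=(\s^*-1)\,u|_{\partial SM}.
\end{equation}
On inward vectors $Jh=2\I h$. Since $\I h$ is symmetric in its two arguments, we may symmetrise the density of $\lambda$. This gives
\begin{equation}\label{weight}
\langle\I h,\I h'\rangle_{L^2(\lambda)}=\langle Jh,mJh'\rangle_{\mathcal H}
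\end{equation}
for a smooth positive symmetric function $m(x,y)$ that is $2\pi$-periodic in each variable. This is where the choice of measure emphasised in \cite{MNP} matters: for the symplectic measure, $m$ would vanish on the diagonal.

For $l\in\{0,2\}$ let $T_l$ be the closure of $J\mathcal S_l$ in $\mathcal H$. For the Euclidean disk these ranges have explicit Fourier descriptions \cite{Mo16}. The next subsection provides a substitute for general metrics.

\subsubsection{Almost diagonal operators}

Call an operator on $\mathcal O$ or $\mathcal H$ \emph{almost diagonal} if its matrix in the above basis satisfies
\[
|A_{\xi\xi'}|\le C_p(1+|\xi-\xi'|)^{-p}\qquad\text{for all }p,
\]
where $\xi=(j,k)$. Let $U_t$, $t\in\R^2$, multiply the basis vector with index $\xi$ by $e^{it\cdot\xi}$. By the Schur test, $A$ is almost diagonal if and only if $t\mapsto U_tAU_{-t}$ is smooth in operator norm. The class is therefore closed under products, adjoints, inverses and contour integrals of resolvents; compare \cite{Ja}. Its members preserve smooth functions.

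The compression to $\mathcal H$ of an almost diagonal operator on $\mathcal O$ is almost diagonal. Indeed, if two indices lie in the half-plane $j>k$, reflecting one of them in the diagonal increases their distance.

On $\mathcal O$ the $U_t$ are translations. So the class contains bounded Fourier multipliers and multiplication by smooth periodic functions. It also contains the operators
\begin{equation}\label{partial}
F\mapsto\int r(x,y,y')F(x,y')\,dy'
\end{equation}
with smooth $r$, and their analogues with $x$ and $y$ exchanged.

\begin{lemma}\label{lem:proj}
Let $A\ge0$ be an almost diagonal operator on $\mathcal H$ with closed range $T$. Then the orthogonal projection $P$ onto $T$ is almost diagonal, and $T\cap\mathcal E=A\mathcal E$.
\end{lemma}

\begin{proof}
The non-zero spectrum of $A$ is bounded away from $0$. Hence $1-P$ is the integral of the resolvent over a small circle about $0$, and it is almost diagonal. So is $(A+1-P)^{-1}$. For $F\in T\cap\mathcal E$ we have $F=A(A+1-P)^{-1}F\in A\mathcal E$. The other inclusion is clear.
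\end{proof}

We now construct almost diagonal operators $A_l\ge0$ such that
\begin{equation}\label{goal}
\ran A_l=T_l,\qquad A_l\mathcal E\subset J\mathcal S_l,\qquad l=0,2 .
\end{equation}

\subsubsection{Conformal directions}

Let $\Sigma u=\sum_k\sgn(k)u_k$, a multiple of the fibrewise Hilbert transform. Write $\Sigma_1$ for its action on $\mathcal O$, and put
\[
\Sigma_2=\s^*\Sigma_1\s^*,\qquad\Sigma_\pm=\tfrac12(\Sigma_1\pm\Sigma_2).
\]
Since $\Sigma_1^2=\Sigma_2^2=1$, we have $\Sigma_+^2+\Sigma_-^2=1$. The operator $\Sigma_+$ commutes with $\s^*$, and $\Sigma_-$ anticommutes with it.

On each fibre $\omega\mapsto y$ is an orientation preserving diffeomorphism. The kernels of the Hilbert transforms in these two variables differ by a multiple of the smooth function
\[
\partial_{y'}\log\Big|\frac{\sin((\omega-\omega')/2)}{\sin((y-y')/4)}\Big| .
\]
Therefore
\begin{equation}\label{sig}
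\Sigma_1=\sgn(-i\partial_y)+R_1,\qquad\Sigma_2=\sgn(-i\partial_x)+R_2,
\end{equation}
where $R_1$ has the form \eqref{partial} and $R_2=\s^*R_1\s^*$. In particular $\Sigma_\pm$ are almost diagonal.

The next lemma restates the range and inversion formulas of \cite{PU04} in data space.

\begin{lemma}\label{lem:PU}
We have $\Sigma_-^2\mathcal E\subset J\mathcal S_0$, and the restriction of $\Sigma_+$ to $T_0$ is compact.
\end{lemma}

\begin{proof}
If $u$ is smooth and odd with $Xu\in\Omega_0$, then comparing Fourier modes gives
\begin{equation}\label{comm}
X\Sigma u=\eta_-u_1-\eta_+u_{-1}\in\Omega_0 .
\end{equation}
Let $F\in\mathcal E$. The function $G=\Sigma_-F$ is smooth, odd and $\s$-invariant. By (F1) it extends to a smooth odd first integral $w$. By \eqref{ftc} and \eqref{comm},
\[
\Sigma_-^2F=\tfrac12(1-\s^*)\Sigma_1G=-\tfrac12J(X\Sigma w)\in J\mathcal S_0 .
\]

Now let $f\in C_c^\infty(M^{\rm int})$, and let $u$ be the odd part of $\int_0^\tau f\circ\varphi_t\,dt$. It is smooth, $Xu=-f$, and $u|_{\partial SM}=\frac12Jf$. By \eqref{ftc} and \eqref{comm},
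\[
\Sigma_+Jf=\tfrac12(1-\s^*)\Sigma_1Jf=-J(X\Sigma u)=-JWf .
\]
By (F2) and Santal\'o's formula, each $q\in C^\infty(M)$ satisfies $|\int_Mfq|\le C(q)\|Jf\|_{\mathcal H}$. The uniform boundedness principle on the Fr\'echet space $C^\infty(M)$ allows us to take $C(q)=C\|q\|_{C^p}$ for some $p$. Applying this to the smooth kernel in (F3) gives
\[
\|\Sigma_+Jf\|_{C^1}\lesssim\|Wf\|_{C^1}\lesssim\|Jf\|_{\mathcal H}.
\]
These functions $Jf$ are dense in $T_0$ by dominated convergence. So $\Sigma_+$ is compact on $T_0$.
\end{proof}

Let $B_0$ be the restriction of $\Sigma_-^2$ to $\mathcal H$. By the lemma it maps $\mathcal H$ into $T_0$, and on $T_0$ it is the identity plus a compact operator. Its range is therefore closed and of finite codimension in $T_0$. As $J\mathcal S_0$ is dense in $T_0$, there are $F_1,\dots,F_p\in J\mathcal S_0$ that span a complement. Put
\[
A_0=B_0B_0^*+\sum_{i\le p}\langle\,\cdot\,,F_i\rangle F_i .
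\]
This operator is almost diagonal and maps $\mathcal E$ into $J\mathcal S_0$. It has the form $BB^*$ for an operator $B$ with closed range $T_0$, so its range is $T_0$. This proves \eqref{goal} for $l=0$.

\subsubsection{Anisotropic directions}

For $a,b\in C^\infty(M)$ consider $u=e^\kappa(ae^{i\omega}+be^{-i\omega})$. Then $Xu\in\mathcal S_2$, and \eqref{eta} gives
\begin{equation}\label{dbar}
(Xu)_2=\partial a\;e^{2i\omega},\qquad(Xu)_{-2}=\bar\partial b\;e^{-2i\omega}.
\end{equation}
The operators $\partial$ and $\bar\partial$ are surjective on $C^\infty(M)$. So every $h\in\mathcal S_2$ is $f+Xu$ with $f\in\mathcal S_0$ and $u$ of this form.

For a pair $q=(a,b)\in L^2(\partial M)^2$ define
\[
\iota q=e^\kappa\big(a(x)e^{i\omega}+b(x)e^{-i\omega}\big)\in\mathcal O,\qquad B_2q=(1-\s^*)\iota q\in\mathcal H .
\]
By \eqref{ftc} and the decomposition above,
\begin{equation}\label{range2}
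J\mathcal S_2=J\mathcal S_0+B_2\big(C^\infty(\partial M)^2\big).
\end{equation}

\begin{lemma}\label{lem:closed}
We have $T_2=T_0+\ran B_2$.
\end{lemma}

\begin{proof}
By \eqref{range2} the right side is a dense subspace of $T_2$. We must show that it is closed.

Let $Q$ be the projection that keeps the positive frequencies of $a$ and the negative frequencies of $b$. If $q$ is smooth, the components of $(1-Q)q$ extend to a smooth antiholomorphic and a smooth holomorphic function. By \eqref{dbar} and \eqref{ftc}, $B_2(1-Q)q\in J\mathcal S_0$. By density $B_2(1-Q)$ maps into $T_0$. It is therefore enough to show that
\[
\Lambda:T_0\oplus\ran Q\to\mathcal H,\qquad\Lambda(F,q)=F+B_2q,
\]
has a left inverse modulo compact operators, since it then has closed range.

We claim that $\Sigma_-\iota Q$ is compact. Let $q=(a,0)$, where $a$ has only positive frequencies. Then $\Sigma_1\iota q=\iota q$. By \eqref{sig},
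\[
\Sigma_2\iota q-\iota q=R_2\iota q-2\cdot\mathbf 1_{\{-i\partial_x<0\}}\big(a(x)\,e^{\kappa+i\omega(x,y)}\big).
\]
As a function of $a$, the first term is an integral operator with a smooth kernel, because $R_2$ integrates over $x$. The second term is a Hankel operator in $x$ whose symbol is smooth in $(x,y)$. Both are compact. The case $q=(0,b)$ is the same with the signs reversed, and the claim follows. Hence $\Sigma_-B_2Q=(1+\s^*)\Sigma_-\iota Q$ is compact.

For $(F,q)\in T_0\oplus\ran Q$ we have
\[
F=\Sigma_-^2\Lambda(F,q)+\Sigma_+^2F-\Sigma_-^2B_2q .
\]
The last two terms are compact in $(F,q)$, by Lemma \ref{lem:PU} and the claim. So $F$, and then $B_2q$, are recovered from $\Lambda(F,q)$ modulo compact operators. Finally,
\[
B_2^*B_2=2\iota^*\iota-2\iota^*\s^*\iota .
\]
Here $\iota^*\iota$ is multiplication by a smooth positive definite $2\times2$ matrix, and $\iota^*\s^*\iota$ is an operator on $\partial M$ with a smooth kernel. So $q$ is recovered from $B_2q$ modulo a compact operator.
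\end{proof}

Put $A_2=A_0+B_2B_2^*$. The operator $\iota\iota^*$ has the form \eqref{partial}, and $B_2B_2^*$ is four times its compression to $\mathcal H$. Hence $A_2$ is almost diagonal. By Lemma \ref{lem:closed} it has the form $BB^*$ for an operator $B$ with closed range $T_2$, so $\ran A_2=T_2$. Since $B_2^*$ maps $\mathcal E$ to smooth pairs, \eqref{range2} gives $A_2\mathcal E\subset J\mathcal S_2$. This proves \eqref{goal} for $l=2$.

\subsubsection{Conclusion}

Take $l=0$ in the isotropic model and $l=2$ in the anisotropic model. By Lemma \ref{lem:proj} and \eqref{goal}, the orthogonal projection $P$ onto $T_l$ is almost diagonal, and
\begin{equation}\label{smoothrange}
T_l\cap\mathcal E=J\mathcal S_l .
\end{equation}
By (F2) or (F4), and Santal\'o's formula, there is a smooth first integral $w$ such that for real $h\in\mathcal S_l$,
\[
\langle\psi,h\rangle_M=\int_{SM}hw=\frac12\int_{\partial SM}Jh\;w\,\langle v,\nu\rangle=\langle Jh,G\rangle_{\mathcal H}.
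\]
Here $G$ is obtained by changing to the coordinates $(x,y)$ and projecting onto $\mathcal H$. Both steps preserve smoothness, so $G\in\mathcal E$.

The operator $PmP+1-P$ is almost diagonal, and it is invertible because $m>0$. It preserves $T_l$. Therefore
\[
F=(PmP+1-P)^{-1}PG
\]
belongs to $T_l\cap\mathcal E$ and satisfies $PmF=PG$. By \eqref{smoothrange}, $F=J\tilde\psi$ for some $\tilde\psi\in\mathcal S_l$. By \eqref{weight},
\[
\langle\I h,\I\tilde\psi\rangle_{L^2(\lambda)}=\langle Jh,mF\rangle_{\mathcal H}=\langle Jh,G\rangle_{\mathcal H}=\langle\psi,h\rangle_M
\]
for all real $h\in\mathcal S_l$. Replacing $\tilde\psi$ by its real part, and passing to continuous $h$ by density, gives \eqref{info}. \qed

\end{document}
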